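\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Uc}{\mathcal U}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Ergodicity in the double-well regime]{Glauber-Exclusion dynamics: ergodicity in the double-well regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 82C22, 60J27}
\keywords{Glauber-Exclusion process, ergodicity, mixing time, nucleation, annihilating interfaces}
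\maketitle

\begin{abstract}
We prove that an attractive and symmetric Glauber-Exclusion process on $\Z$ whose hydrodynamic equation has a double-well potential is exponentially ergodic for every sufficiently large stirring rate $N^2$. Its relaxation time is $e^{\Theta(N)}$, and on a ring of $L$ sites its mixing time is $O(\log L)$ as $L\to\infty$. In particular, fast stirring does not create a phase transition in the model of De Masi, Ferrari and Lebowitz at any temperature in the bistable range.
\end{abstract}

\section{Introduction}

De Masi, Ferrari and Lebowitz \cite{DFL} superposed a fast symmetric simple exclusion process on the Glauber dynamics of the one-dimensional Ising model. At low temperature they obtained, in the hydrodynamic limit, a reaction-diffusion equation with two stable equilibria, although the Ising chain has only one phase. This leaves a basic question: does the particle system on $\Z$ have two stationary distributions, or does the bistability belong only to the limit? We show that the stationary distribution is unique for all large stirring rates.

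Let $\Omega:=\{-1,1\}^{\Z}$ and consider the generator
\[
L_Nf(\eta):=\sum_{x}c(x,\eta)\big(f(\eta^x)-f(\eta)\big)+\frac{N^2}{2}\sum_x\big(f(\eta^{x,x+1})-f(\eta)\big),
\]
where $\eta^x$ has the spin at $x$ flipped and $\eta^{x,x+1}$ has the spins at $x$ and $x+1$ exchanged. The jump rate is translation invariant, has finite range, does not depend on $N$, and satisfies $c(x,\eta)\ge c_0>0$. We assume that it is \emph{attractive}: it increases with $\eta$ on $\{\eta(x)=-1\}$ and decreases with $\eta$ on $\{\eta(x)=1\}$. We also assume that it is \emph{symmetric}, that is, invariant under $\eta\mapsto-\eta$ and under the reflection of $\Z$. The hydrodynamic equation is
\begin{equation}\label{eq:pde}
\partial_tu=\tfrac12\partial_x^2u+R(u),\qquad R(\rho):=\E_{\nu_\rho}[-2\eta(0)c(0,\eta)],
\end{equation}
where $\nu_\rho$ is the product measure with mean $\rho$. Write $R=-V'$. We call $V$ a \emph{double well} if the zeros of $R$ in $[-1,1]$ are $0$ and $\pm\rho_*$, with $R'(0)>0>R'(\rho_*)$. By symmetry the two wells have equal depth.

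Let $\eta^\pm_t$ be the monotonically coupled processes started from the constant configurations $\pm\1$, and put
\[
\theta_N(t):=\Pb\big(\eta^+_t(0)\ne\eta^-_t(0)\big)=\E\,\eta_t^+(0).
\]
Any two initial conditions give laws on a finite set $A$ at total-variation distance at most $|A|\theta_N(t)$. We write $t_{\rm mix}^{N,L}(\delta)$ for the total-variation mixing time of the same dynamics on $\Z/L\Z$.

\begin{theorem}\label{thm:main}
Suppose that the jump rate is attractive and symmetric and that $V$ is a double well. There exist constants $c,C,N_0>0$, numbers $\Gamma_N\in[e^{-CN},e^{-cN}]$ and $\e_N\to0$ such that for every $N\ge N_0$,
\[
\theta_N(t)\le2\exp\big(-e^{-\e_NN}\Gamma_N\,t\big)\qquad\text{for all }t\ge0.
\]
In particular the process on $\Z$ has a unique stationary distribution and converges to it exponentially fast from every initial condition. Moreover $\theta_N(t)\ge\rho_*/2$ for $t\le e^{-\e_NN}/\Gamma_N$, and
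\[
t_{\rm mix}^{N,L}(\delta)\le\frac{e^{\e_NN}}{\Gamma_N}\log\frac L\delta\qquad\text{for all }L\ge e^{CN},\ 0<\delta<1.
\]
\end{theorem}

The number $\Gamma_N$ is a nucleation probability for one phase inside the other; see Lemma \ref{lem:nuc}. The model of \cite{DFL} has
\[
c(x,\eta)=1-\gamma\eta(x)\big(\eta(x-1)+\eta(x+1)\big)+\gamma^2\eta(x-1)\eta(x+1),
\]
so that $R(\rho)=2(2\gamma-1)\rho-2\gamma^2\rho^3$. The theorem applies to every $\gamma\in(1/2,1)$, which is the whole bistable range.

Let us describe what was known. On the ring of $N$ sites, which has macroscopic length one, the mixing time reflects the shape of $V$. Tanaka and Tsunoda \cite{TT} proved the bound $O(\log N)$ for strictly convex $V$. Tran \cite{Tran} proved cutoff in dimensions one and two when $R$ has a single, stable zero. Tsunoda \cite{Ts} proved exponentially slow mixing when $V$ has several wells. Slow mixing on this ring does not tell whether there are two phases on $\Z$.

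On $\Z$, ergodicity was proved by Ferrari \cite{Fe} for $\gamma<1/3$ and any stirring rate, and by Neuhauser \cite{Ne} for slow stirring. The closest results are those of Brassesco, Presutti, Sidoravicius and Vares for fast stirring. They treat $\gamma<1/2$ \cite{BPSV1}, and the bistable model with an external field that makes one well deeper \cite{BPSV2}. In the latter case the deeper phase invades the other at linear speed, as in the work of Durrett and Neuhauser \cite{DN}. Without a field the fronts of \eqref{eq:pde} stand still, and to our knowledge this case was open. It does not follow from a general principle. Gray's positive rates theorem \cite{Gray} concerns nearest-neighbour flips of single spins, and one-dimensional systems with positive rates need not be ergodic \cite{Gacs}; see \cite{GM} for a recent account.

Our proof follows the walls between the two phases. They diffuse, annihilate on contact, and are created in pairs by nucleation. The difficulty is that a wall can also split into three. The process is not reversible, so there is no energy with which to compare the two rates, and splitting could be exponentially more frequent than nucleation. We therefore first remove nucleation by a local monotone modification of the dynamics. For the modified dynamics we show, by induction on scales, that a wall stays thin up to time $e^{CN}$ for every $C$. The magnetization is then almost conserved. When nucleation is restored, the magnetization relaxes at rate $\Gamma_N$, and path coupling \cite{BD} gives the theorem.

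The prediction that rare splitting is irrelevant goes back to Cardy and T\"auber \cite{CT}. The induction adapts the count of inversions used for voter model interfaces by Cox and Durrett \cite{CD} and by Sturm and Swart \cite{SS}. Their exact martingales are replaced here by inequalities that follow from attractiveness. We also use the logarithmic deformation familiar from the Mermin--Wagner theorem \cite{MW}, and a comparison of stirring particles with independent walks in the spirit of \cite{DFL,TT}.

\begin{example}[The Chafee--Infante rates]
Let the rate be $a+8b$, $a+2b$ or $a$ according as two, one or none of the neighbours of $x$ disagree with $\eta(x)$. Then $R(\rho)=2(b-a)\rho-2b\rho^3$. The case $b<a$ is covered by \cite{TT}, and Theorem \ref{thm:main} applies when $b>a>0$.
\end{example}

\begin{remark}
We do not treat intermediate stirring rates, the degenerate case $\gamma=1/2$, or wells of equal depth without symmetry.
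\end{remark}

In Section \ref{sec:main} we deduce Theorem \ref{thm:main} from two lemmas, one on nucleation and one on coarsening. Section \ref{sec:coarse} proves the coarsening lemma from three estimates on short scales. These estimates and the nucleation lemma are proved in Section \ref{sec:base}. Appendix \ref{sec:app} contains the hydrodynamic estimates.

\smallskip
\noindent\textbf{Notation.} Constants $c,C>0$ may change from line to line, and $N$ is always large. We write $A\ls B$ if $A\le e^{o(N)}B$, uniformly in the free variables. The letter $\Lambda$ denotes a quantity with $1\le\Lambda\ls1$. A probability is \emph{negligible} if it is smaller than $e^{-CN}$ for every $C$. Except in the last step of Section \ref{sec:main}, all times and distances are at most $e^{CN}$. Negligible events can therefore be discarded from union bounds and expectations, and we do so without comment. Integer parts are mostly omitted.

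\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Monotone coupling}
Each bond carries Poisson \emph{exchange marks} of rate $N^2/2$. Each site carries \emph{flip marks} of rate $\lambda:=2\max c(0,\cdot)$, with independent uniform labels in $[0,1]$. At a flip mark the spin becomes $+1$ if the label is at most $p(x,\eta)$, and $-1$ otherwise. Here $p=c(x,\eta)/\lambda$ if $\eta(x)=-1$, and $p=1-c(x,\eta)/\lambda$ if $\eta(x)=1$. The function $p$ is increasing, so the \emph{solutions} built from these marks preserve order. Marks with label below $c_0/\lambda$ or above $1-c_0/\lambda$ set the spin regardless of $\eta$; we call them \emph{resets}.

The set of sites that influence a given spin, or are influenced by it, is dominated by a branching random walk. Exponential moments with weights $e^{\pm x/N}$ give the \emph{finite speed} bound
\begin{equation}\label{eq:speed}
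\Pb(\text{this set reaches distance $dN$ within time $t$})\le2e^{Ct-d}.
\end{equation}

\subsection{Removing nucleation}\label{sec:censor}
Let $M$ be a time and $r:=C_1MN$, with $C_1$ a large constant. Let $\Phi_k\eta(x)$ be the spin at $(x,kM)$ of the solution started from $\eta$ at time $(k-1)M$, after deleting all marks that involve a site outside $[x-r,x+r]$. By \eqref{eq:speed}, outside an event of probability $e^{-M}$ the deletion changes this spin for no $\eta$.

For $\Phi_k(-\1)\le\eta\le\Phi_k\1$ and $\zeta\in\Omega$, put $B:=[x-2r,x+2r]$ and
\[
H_k(\eta,\zeta)(x):=\begin{cases}\zeta(x)&\text{if $\Phi_k\1=\Phi_k(-\1)$ on $B$ (a \emph{tie})},\\ \pm1&\text{if there is no tie and $\eta=\Phi_k(\pm\1)$ on $B$},\\ \eta(x)&\text{otherwise.}\end{cases}
\]
This is increasing in both arguments. The \emph{censored dynamics} is
\[
\Psi_k\zeta:=H_k(\Phi_k\zeta,\zeta),\qquad\Psi_{k,n}:=\Psi_n\circ\dots\circ\Psi_{k+1}.
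\]
The $\Psi_k$ are independent, identically distributed, increasing maps of range $3r$. Their law is invariant under translations, reflection and spin flip, and \emph{they fix $\1$ and $-\1$}. We count time in steps and write $\Fc_k$ for the $\sigma$-algebra of the marks up to time $kM$.

The \emph{skeleton} of an orbit $\xi_k=\Phi_k\xi_{k-1}$ is defined by $\hat\xi_0:=\xi_0$ and $\hat\xi_k:=H_k(\xi_k,\hat\xi_{k-1})$. If $\Phi_k\1(x)\ne\Phi_k(-\1)(x)$, then $\hat\xi_k(x)=\xi_k(x)$. Consequently:
\begin{equation}\label{eq:skel}
\begin{gathered}
\text{two orbits agree wherever their skeletons agree;}\\
\hat\xi_k(x)=\pm1\ \text{ implies }\ \xi_k(x)=\Phi_k(\pm\1)(x).
\end{gathered}
\end{equation}

For $k\ge2$, call $x$ a \emph{defect at step $k$} if some $z$ with $|z-x|\le2r$ satisfies one of the following:
\begin{itemize}
\item $\Phi_k\Phi_{k-1}(\pm\1)(z)\ne\Phi_k(\pm\1)(z)$ for one of the two signs;
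\item $\Phi_{k-1}\1=\Phi_{k-1}(-\1)$ on $[z-r,z+r]$.
\end{itemize}
Defects at step $k$ depend only on $\Phi_{k-1}$ and $\Phi_k$, and there are none at step $1$. For every orbit,
\begin{equation}\label{eq:defect}
\hat\xi_k(x)=\Psi_k\hat\xi_{k-1}(x)\quad\text{unless $x$ is a defect at step $k$.}
\end{equation}
To see this, it suffices to check that $\Phi_k\hat\xi_{k-1}(z)=\Phi_k\xi_{k-1}(z)$ for $|z-x|\le2r$. If the two inputs differ on $[z-r,z+r]$, then $\xi_{k-1}$ equals $\Phi_{k-1}\1$, say, on this interval. No site of the interval is a tie or is replaced by $-1$. So both inputs lie between $\Phi_{k-1}\1$ and $\1$ there, and these two have the same image at $z$.

We use two values of $M$: multiples $M_1\sim\log^2N$ and $M_2\sim N^3$ of a constant $T_*$ fixed in Lemma \ref{lem:wells}. In this section and the next, $M=M_2$. Then $r\ls1$, and the deletion of marks has negligible effect.

\begin{lemma}[Nucleation]\label{lem:nuc}
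There is a decreasing event $\Nc$, depending on the spins in $[-N^2,N^2]$, such that every $\zeta$ has $\zeta\in\Nc$ or $-\zeta\in\Nc$, and the following hold with $\Gamma=\Gamma_N:=\Pb(\Phi_2\Phi_1\1\in\Nc)$.
\begin{enumerate}
\item[(i)] $e^{-CN}\le\Gamma\le e^{-cN}$, and a given site is a defect at a given step with probability $\ls\Gamma$.
\item[(ii)] For each $Y\ls1$ there is $n\ls1$ with this property. For all $\zeta\in\Nc$, with probability $\gs1$, some $\Psi_{0,k}\zeta$ with $k\le n$ equals $-1$ on an interval of length $Y$ contained in $[-n,n]$.
\item[(iii)] $\E\,\Phi_1\1(0)\ge3\rho_*/4$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Coarsening]\label{lem:coarse}
Fix $C$ and write $\zeta_t:=\Psi_{0,t}\zeta$. The following hold uniformly in $1\le t\le e^{CN}$ and in the initial configurations.
\begin{enumerate}
\item[(i)] There is $\Lambda\ls1$ such that if $\zeta=\zeta'$ on $[0,\infty)$, then $\zeta_s=\zeta'_s$ on $[\Lambda\sqrt t,\infty)$ for all $s\le t$, up to a negligible event.
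\item[(ii)] If $\zeta,\zeta'$ differ at one site, then $\Pb(\zeta_t\ne\zeta_t')\ls t^{-1/2}$.
\item[(iii)] There is $Y\ls1$ such that if $\zeta$ is $-1$ on an interval of length $Y$ and $+1$ elsewhere, then $\E\,\#\{x:\zeta_t(x)=-1\}\gs1$.
\item[(iv)] Let $K=\lceil e^{\delta N}\rceil$ with $\delta>0$ small enough, let $t\ge K^{1000}$, and let $\zeta$ have a translation-invariant law. Then $|\E\zeta_s(0)-\E\zeta_t(0)|\ls K^{-1}$ for $t/K\le s\le t$, and $\zeta_t$ is constant on $[0,K^{-19}\sqrt t]$ except with probability $\ls K^{-1}$.
\end{enumerate}
\end{lemma}

By reflection, (i) also holds for left half-lines. By passing through an intermediate configuration, it holds for intervals.

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: the effect of defects.}
Let $\xi$ be an orbit and $j\le n$. By \eqref{eq:defect}, $\Psi_{j,n}\hat\xi_j$ and $\Psi_{j-1,n}\hat\xi_{j-1}$ are the images under $\Psi_{j,n}$ of two configurations that differ only at the defects of step $j$. The map $\Psi_{j,n}$ is independent of $\Fc_j$. Change one site at a time and use Lemma \ref{lem:coarse}(i),(ii). With $s=n-j+1$, this gives for any interval $J$
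\begin{equation}\label{eq:one}
\begin{split}
&\Pb\big(\Psi_{j,n}\hat\xi_j\ne\Psi_{j-1,n}\hat\xi_{j-1}\text{ somewhere in }J\mid\Fc_j\big)\\
&\qquad\ls s^{-1/2}\,\#\{\text{defects at step $j$ within distance $\Lambda\sqrt s$ of $J$}\}.
\end{split}
\end{equation}
Summing over $k<j\le n$, we obtain
\begin{equation}\label{eq:sum}
\Pb\big(\hat\xi_n\ne\Psi_{k,n}\hat\xi_k\text{ somewhere in }J\big)\ls\Gamma\big(|J|\sqrt{n-k}+n-k\big).
\end{equation}
Let $\xi^\pm$ be the orbits of $\pm\1$. Then $\Pb(\hat\xi^+_n(0)=-1)\ls\Gamma n$. Together with \eqref{eq:skel}, Lemma \ref{lem:nuc}(iii) and the monotonicity of $\theta_N$, this proves the lower bound in the theorem.

\smallskip
\emph{Step 2: disagreements spread diffusively.}
Let two orbits agree on $[0,\infty)$ at step $0$, and put $J=[\Lambda\sqrt T,\Lambda\sqrt T+r]$. The $\Psi$-orbits of their initial configurations agree on $J$ up to step $T$.

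Under the censored dynamics, a change at distance $d$ from $J$ must survive $(d/\Lambda)^2$ steps in order to reach $J$. This has probability $\ls1/(1+d)$, and the probability of reaching $J$ within $T$ steps is negligible if $d>\Lambda\sqrt T$. Telescope as in Step 1. Each skeleton then agrees with the corresponding $\Psi$-orbit on $J$ at all steps up to $T$, except with probability $\ls\Gamma T$.

Choose $T\gs1/\Gamma$ so that this probability is below $1/5$. By \eqref{eq:skel}, with probability at least $1/2$ the two orbits agree on $J$, and hence to its right, for $T$ steps. Restart the argument each time the disagreement reaches the current $J$. The probability of $N^2$ restarts within $T$ steps is negligible. Therefore
\begin{equation}\label{eq:spread}
\text{in $n\ls1/\Gamma$ steps a disagreement spreads by a distance $\ls\Gamma^{-1/2}$.}
\end{equation}

\smallskip
\emph{Step 3: the magnetization becomes small.}
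Fix $K=\lceil e^{\delta N}\rceil$, and let $T$ now be the multiple of $K$ nearest to $K^{-50}/\Gamma$. For $\delta$ small, $T$ exceeds any prescribed power of $K$. The sequence
\[
m(k):=\E\hat\xi^+_k(0)=\Pb\big(\hat\xi^+_k(0)\ne\hat\xi^-_k(0)\big)
\]
is nonincreasing by monotonicity. Let $k>K^{40}T$, and let $J$ be the centred interval of length $K\sqrt T$.

Run the censored dynamics from step $k-K^{40}T$. Lemma \ref{lem:coarse}(iv) and \eqref{eq:sum} give
\begin{equation}\label{eq:pure}
\Pb(\hat\xi^+_{k}\text{ is not constant on }J)\ls K^{-1},
\end{equation}
and the same holds at step $k-1$. Next run it from step $k-T/K$, and use Lemma \ref{lem:coarse}(iv) with $K^{51}$ in place of $K$. By \eqref{eq:one}, the defects of these $T/K$ steps contribute $\ls\Gamma T/K$. Thus
\begin{equation}\label{eq:cons}
\big|\E\,\Psi_{k,k+T}\hat\xi_k^+(0)-m(k)\big|\ls K^{-51}.
\end{equation}

Put $k_j:=k+jK$. Then $m(k+T)-\E\,\Psi_{k,k+T}\hat\xi^+_k(0)=\sum_{0\le j<T/K}\E A_j$, where
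\[
A_j:=\Psi_{k_{j+1},k+T}\hat\xi^+_{k_{j+1}}(0)-\Psi_{k_j,k+T}\hat\xi^+_{k_j}(0).
\]
Let $A_j^\pm$ be the same quantity for the orbit started from $\pm\1$ at step $k_j-1$. By symmetry $\E A_j^\pm=\mp g_j$ for some $g_j\ge0$. Let $B^\pm_j$ be the event that $\hat\xi^+_{k_j-1}=\pm1$ on $J$; it is independent of $A_j^\pm$.

Suppose that $B_j^\pm$ occurs and that $J$ contains no defect at step $k_j$. Then $\xi^+_{k_j}=\Phi_{k_j}(\pm\1)$ on $J$, away from its ends. Hence $A_j=A_j^\pm$, by the finite range and Lemma \ref{lem:coarse}(i). The remaining event belongs to $\Fc_{k_j}$ and has probability $\ls K^{-1}$ by \eqref{eq:pure}.

We bound $A_j$ and $A^\pm_j$ on the remaining event using \eqref{eq:one}. The defects at step $k_j+1$ contribute $\ls\Gamma$. The later ones are independent of $\Fc_{k_j}$ and contribute $\ls\Gamma K\cdot K^{-1}$. Also $g_j\ls\Gamma K$, and
\[
\Pb(B_j^+)-\Pb(B_j^-)\ge m(k_j-1)-\Lambda/K\ge m(k+T)-\Lambda/K.
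\]
It follows that
\begin{equation}\label{eq:Aj}
\E A_j\le-g_j\,m(k+T)+\Lambda\Gamma.
\end{equation}

We claim that $g_j\gs\Gamma K$. Consider the orbit $\xi$ defining $A_j^+$. Let $\sigma$ be the first of its initial $K/2$ steps at which $\xi_\sigma(x+\cdot)\in\Nc$ for some $x\in[0,\sqrt T]$. Restarting from $\1$ exhibits $\gs K\sqrt T$ independent events of probability $\Gamma$, each of which implies that $\sigma$ exists. Since $\Gamma K\sqrt T\le1$, the step $\sigma$ exists with probability $\gs\Gamma K\sqrt T$.

Condition on $\Fc_\sigma$. With probability $\gs1$, the $\Psi$-orbit of $\xi_\sigma$ produces a minus interval of length $Y$ near $x$, by Lemma \ref{lem:nuc}(ii). Let $\chi$ be the $\Psi$-orbit of this interval alone. By Lemma \ref{lem:coarse}(iii), at step $k+T$ it has on average $\gs1$ minus sites, all within distance $\ls\sqrt T$ of the origin.

We have $\hat\xi_{k_{j+1}}\le\chi_{k_{j+1}}$ unless there is a defect within distance $\ls K$ of $x$ at one of the steps $\sigma+2,\dots,k_{j+1}$. Such a defect has conditional probability $\ls\Gamma K^2$. Given $\Fc_{k_{j+1}}$, the expected final number of minus sites of $\chi$ is $\ls K$, by Lemma \ref{lem:coarse}(i),(ii). So these defects cost only $\ls\Gamma K^3$. Dividing by the number of sites, which is $\ls\sqrt T$, and using translation invariance proves the claim.

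Summing \eqref{eq:Aj} and using \eqref{eq:cons} yields
\[
\big(1+K^{-50}/\Lambda\big)\,m(k+T)\le m(k)+\Lambda K^{-51}.
\]
After $N\Lambda K^{50}$ iterations, we obtain $m(n_0)\ls K^{-1}$ for some $n_0\ls1/\Gamma$.

\smallskip
\emph{Step 4: path coupling.}
Let $n_1:=1/(\Gamma K)$ and $t_*:=(n_0+n_1)M\ls1/\Gamma$. Let $B\ls\Gamma^{-1/2}$ be an integer, at least $N$, that bounds the spread \eqref{eq:spread} in $n_0+n_1$ steps. Let $J$ be an interval of length $4B$.

By Lemma \ref{lem:coarse}(i),(ii), the images of $\hat\xi^\pm_{n_0}$ under $n_1$ censored steps differ on $J$ with probability
\[
\ls m(n_0)\,(|J|+\sqrt{n_1})/\sqrt{n_1}\ls K^{-1/2}.
\]
The error \eqref{eq:sum} is also $\ls K^{-1/2}$. By \eqref{eq:skel}, $\eta^+_{t_*}$ and $\eta^-_{t_*}$ agree on $J$ except with probability $\ls K^{-1/2}$.

Divide $\Z$ into blocks of length between $B$ and $2B$, and consider two solutions that initially differ in one block only. They lie between $\eta^-$ and $\eta^+$. So at time $t_*$ they differ in a given block with probability $\ls K^{-1/2}$. If that block is $d\ge2$ blocks away, the probability is negligible by \eqref{eq:spread}, and is at most $4Be^{Ct_*-(d-1)}$ by \eqref{eq:speed}. These bounds sum to at most $1/2$.

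Changing one block at a time, we conclude that $\eta^+_{jt_*}$ and $\eta^-_{jt_*}$ differ in a given block with probability at most $2^{-j}$. This is the upper bound on $\theta_N$. On a ring with $L\ge e^{CN}$ and $C$ large, the same one-block estimates hold by \eqref{eq:speed}. A union bound over the blocks then gives the mixing time.
\end{proof}

\section{Proof of Lemma \ref{lem:coarse}}\label{sec:coarse}

Only the censored dynamics appears in this section. We write $\zeta_t=\Psi_{0,t}\zeta$.

\subsection{A single wall}
A \emph{wall} is a configuration equal to $+1$ near $-\infty$ and to $-1$ near $+\infty$. Let $X^-$ be its first minus site and $X^+-1$ its last plus site. Let $X$ be the number of plus sites in $[0,\infty)$ minus the number of minus sites in $(-\infty,0)$. Then $X^-\le X\le X^+$. The wall is \emph{sharp} if $X^-=X^+$, and \emph{thin} if $X^+-X^-\le10r$.

Every wall lies between the sharp walls at $X^-$ and $X^+$. For the orbit of the sharp wall at $0$, symmetry shows that $(X^-_t,X_t,X^+_t)$ has the law of $(-X^+_t,-X_t,-X^-_t)$. Hence for the orbit of any wall,
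\begin{equation}\label{eq:mart}
X^-_s\le\E[X_t\mid\Fc_s]\le X^+_s\qquad(s\le t).
\end{equation}

Two configurations \emph{differ across a zone of length $y$} if, on each of the two half-lines outside some interval of length $y$, both are constant with the same sign. The next lemma is proved in Section \ref{sec:base}.

\begin{lemma}\label{lem:input}
Start from the sharp wall at $0$ in (i) and (ii).
\begin{enumerate}
\item[(i)] For some $c_1>0$, the wall is thin at all times up to $T_0:=e^{c_1N}$ with probability at least $1-1/T_0$.
\item[(ii)] There is $t_1\ls1$ with $\Pb(X^-_{t_1}>10r)\gs1$.
\item[(iii)] For each $Y\ls1$ there is $t\ls1$ such that two configurations differing across a zone of length $Y$ coalesce by time $t$ with probability $\gs1$.
\end{enumerate}
\end{lemma}

Put $\e:=T_0^{-1/2}$, and let $K=\lceil e^{\delta N}\rceil$ satisfy $K^{1000}\le1/\e$. Say that $\mathcal H(T)$ holds if the orbit of the sharp wall at $0$ satisfies, uniformly in $t\le T$,
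\begin{align}
&\Pb(\zeta_t\text{ is not thin})\ls\e,\label{eq:H1}\\
&\max_{s\le t}\,\max(X^+_s,-X^-_s)\le\Lambda\sqrt t\quad\text{up to a negligible event}.\label{eq:H2}
\end{align}
We shall show that $\mathcal H(T)$ implies $\mathcal H(KT)$ for $T_0\le T\le e^{CN}$. Only a bounded number of iterations is needed, so losses of the form $e^{o(N)}$ do no harm.

First, $\mathcal H(T_0)$ holds. Indeed, \eqref{eq:H1} is Lemma \ref{lem:input}(i). Until the wall ceases to be thin, the martingale \eqref{eq:mart} has increments at most $Cr$. So $\max_{s\le t}X^+_s\le Cr\sqrt t$ with probability at least $1/2$. Restart from a sharp wall whenever this bound is exceeded; $N^2$ restarts have negligible probability. This gives \eqref{eq:H2}.

Assume $\mathcal H(T)$ from now on. For $t\le T$,
\[
\E X^+_t=-\E X^-_t\ls1+\e\sqrt t,\qquad\E(X^+_t-X^-_t)^2\ls1+\e t.
\]
Whenever the wall is thin, Lemma \ref{lem:input}(ii) shows that the martingale \eqref{eq:mart} increases by at least $1$ in the next $t_1$ steps with probability $\gs1$. Thus $\Var X_t\gs t$ for $t\ge t_1$. Consequently $\Var X^-_t\gs t$ for all $t\le T$ above a threshold that is $\ls1$.

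The bound \eqref{eq:H2} extends at once to $T<t\le KT$. Cut time into at most $2K$ periods of length $t/K$, and restart from the sharp wall at $X^+$ after each. The increments are independent, are bounded by $\Lambda\sqrt{t/K}$, and have total mean $\ls K+K\e\sqrt t\ls\sqrt t$. Hoeffding's inequality applies. Bounded multiples of $KT$ are covered by concatenation.

\subsection{Growth and disappearance of an interval}
With $\Lambda$ as in $\mathcal H(T)$, put $\tau(y):=\lfloor(y/20\Lambda)^2\rfloor$. Suppose that $\tau(y)\le T$ and that $y$ exceeds a threshold $y_*\ls1$. Let $\Delta$ be $X^-_{\tau(y)}$ for the sharp wall at $0$. After a change on a negligible event, $|\Delta|\le y/20$, and $\Delta$ depends only on the marks within distance $y/10$ of $0$. We have
\begin{equation}\label{eq:Delta}
w:=|\E\Delta|\ls1+\e y,\qquad\sigma^2:=\Var\Delta\gs y^2.
\end{equation}
Monotonicity, the finite range and the fact that $\pm\1$ are fixed give the following basic property.
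\begin{quote}
(I) Let $\zeta$ be constant on an interval of length at least $y$, or on a half-line. Then $\zeta_{\tau(y)}$ has the same sign on the interval obtained by moving each end outwards by a copy of $\Delta$. Copies attached to ends at distance at least $y$ are independent. At intermediate times the sign is preserved except within $y/20$ of the ends.
\end{quote}

Consider a sequence $y_{j+1}=y_j\pm(\Delta+\Delta')$, with independent displacements taken at scale $y_j$. Put $\beta=1/N$, so that $y^\beta$ is bounded for $y\le e^{CN}$. If $y_*\ls1$ is large enough, Taylor's formula and \eqref{eq:Delta} give, for $y_j\ge y_*$,
\begin{equation}\label{eq:ruin}
\E[y_{j+1}^{1+\beta}\mid y_j]-y_j^{1+\beta}\gs y_j,\qquad y_j^{1-\beta}-\E[y_{j+1}^{1-\beta}\mid y_j]\gs y_j.
\end{equation}

\begin{lemma}\label{lem:interval}
Let $t\le T/10$.
\begin{enumerate}
\item[(a)] Two configurations differing across a zone of length $y$ coalesce by time $t$ except with probability $\ls y/\sqrt t$.
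\item[(b)] Parts (i) and (iii) of Lemma \ref{lem:coarse} hold at time $t$.
\item[(c)] For all $\zeta$, $x$ and $y\ge4y_*$, call $s<t$ bad if $\zeta_s$ has no constant interval of length $y$ within distance $\Lambda\sqrt t$ of $x$, for a suitable $\Lambda\ls1$. The expected fraction of bad times is $\ls y/\sqrt t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) While the zone has length at least $y_*$, follow it by applying (I) to the two half-lines. When it is shorter, wait for the time given by Lemma \ref{lem:input}(iii). Then either the configurations coalesce, with probability at least some $p\gs1$, or the zone has length at most some $y'\ls1$.

Give a zone of length $z$ the value $z^{1-\beta}+(y'+1)/p$, and give coalescence the value $0$. By \eqref{eq:ruin}, a stage starting at length $z$ decreases the value in mean by $\gs\max(z,1)$, and it lasts $\ls\max(z,1)^2$. Stop if the length reaches $\sqrt t$. This has probability $\ls y/\sqrt t$, and the expected duration of the procedure is $\ls y\sqrt t$. Markov's inequality gives (a).

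(b) An \emph{attempt} starts from a constant interval of length $4y_*$. It follows this interval by (I) until the length is at most $y_*$ (failure) or at least $40\Lambda\sqrt t+8y_*$ (success). After a success, the middle half of the interval persists for time $t$. Optional stopping in \eqref{eq:ruin} gives
\begin{equation}\label{eq:attempt}
\Pb(\text{success})\gs t^{-1/2},\qquad\E\sum_jy_j\ls1.
\end{equation}
Stop also at the stage in progress at time $t$. The first inequality in \eqref{eq:ruin} shows that the expected length of the interval at time $t$, counted as $0$ after a failure, is $\gs1$. This is Lemma \ref{lem:coarse}(iii) with $Y=4y_*$.

By Lemma \ref{lem:nuc}(ii) and symmetry, from any configuration an attempt can be started within distance $\ls1$ of a prescribed site, within time $\ls1$, with probability $\gs1$. If no attempt starts in that time, we count a failure. By \eqref{eq:attempt}, the expected number of attempts up to the first success is $\ls\sqrt t$.

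To prove Lemma \ref{lem:coarse}(i), prescribe each time a site far enough to the right of the rightmost disagreement, at distance $\ls1$, that the initial interval is common to both orbits. The interval followed by the attempt then remains common to both, and the disagreement cannot cross it. During one attempt the disagreement thus advances by at most $\Lambda+2\sum_jy_j$, which has mean $\ls1$. After a success it is blocked for time $t$. By Wald's inequality, its advance in time $t$ is $\ls\sqrt t$ with probability at least $1/2$. Restarting $N^2$ times finishes the proof.

(c) Make all attempts at $x$. By \eqref{eq:H2}, they stay within distance $\ls\sqrt t$ of $x$ up to time $t$. In one attempt, the time spent waiting or in stages with $y_j\le2y$ is $\ls1+y\sum_jy_j$, which has mean $\ls y$. There are on average $\ls\sqrt t$ attempts. After a success there are no bad times, unless $y\gs\sqrt t$, in which case the claim is trivial.
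\end{proof}

\subsection{Finitely many walls}\label{sec:many}
Let $K^{1000}\le t\le KT$, and set
\[
d:=K^{-20}\sqrt t,\qquad y:=K^{-142}\sqrt t,\qquad\tau:=\tau(y).
\]
Consider an initial configuration whose sign changes lie in an interval of length $\ls\sqrt t$. By \eqref{eq:H2} this remains true for a time of order $t$. We count sites inside a fixed interval so large that its ends play no role.

A \emph{gap} is a maximal constant interval. It is \emph{long} if it has more than $y$ sites. For $z\ge y$, let $E^\pm_z(\zeta)$ be the set of $x$ such that $\zeta=\pm1$ on $[x,x+z]$. Let $U_z(\zeta)$ be the number of sites that belong to neither set.

Apply (I) to all long gaps. Write $\Delta_e$ for the displacement of the end $e$, and $\Delta_I$ for the sum over the two ends of the gap $I$. The moved gaps may overlap. However, since $|\Delta_e|\le y/20$, those of the same sign become disjoint when their last $z$ sites are removed. Therefore
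\begin{equation}\label{eq:erode}
|E^\pm_z(\zeta_\tau)|\ge\sum_{I\text{ long, of sign }\pm}(|I|+\Delta_I-z)_+.
\end{equation}
For the same reason,
\begin{equation}\label{eq:gain}
\1_{E^\pm_y(\zeta_\tau)}=\1_{E^\pm_y(\zeta)}+\sum_eJ_e+G^\pm\quad\text{with }G^\pm\ge0.
\end{equation}
Here $J_e$ is the signed indicator of the segment swept by the corresponding end of $E_y^\pm(\zeta)$, and has total mass $\Delta_e$. We write $|G^\pm|$ for the total mass of $G^\pm$.

There are $\ls\sqrt t/y$ ends, and time $t$ consists of $\ls K^{284}$ periods. By \eqref{eq:Delta}, the sum of $w$ over all ends and all periods is $\ls K^{-70}\sqrt t$. A last period shorter than $\tau$ obeys the same bounds. Add \eqref{eq:erode} or \eqref{eq:gain} over the two signs, and use $U_y\ge0$. For $s\le t$ we obtain
\begin{equation}\label{eq:track}
\begin{gathered}
\E U_z(\zeta_s)\le U_z(\zeta)+\Lambda K^{-70}\sqrt t,\\
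\E\sum_{\rm periods}(|G^+|+|G^-|)\ls U_y(\zeta)+K^{-70}\sqrt t,\\
\big|\E\,\#\{\zeta_s=1\}-\#\{\zeta=1\}\big|\ls U_y(\zeta)+K^{-70}\sqrt t.
\end{gathered}
\end{equation}
For the last line, note that the number of sites of sign $\pm$ lies between $|E_y^\pm|$ and $|E_y^\pm|+U_y$.

Call a configuration \emph{clean} if its sign changes form groups of odd cardinality and width at most $10r$, at mutual distances at least $d/2$. There are then $\ls K^{20}$ groups. So $U_z\ls K^{20}z$, and the right sides of the last two lines of \eqref{eq:track} are $\ls K^{-70}\sqrt t$.

\begin{lemma}\label{lem:clean}
We have $t^{-1}\sum_{s<t}\Pb(\zeta_s\text{ is not clean})\ls K^{-20}$.
\end{lemma}

\begin{proof}
Average \eqref{eq:erode} over $y\le z<y+2d$. The function $\ell\mapsto(2d)^{-1}\sum_z(\ell-z)_+$ is convex and $1$-Lipschitz, with second difference $1/(2d)$ on $[y,y+2d)$. So in one period, each gap with length in $[2y,d]$ decreases the mean of $(2d)^{-1}\sum_zU_z$ by at least $\sigma^2/(2d)$, apart from the drift terms already estimated.

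This nonnegative quantity is initially $\ls\sqrt t$. Apply the bound along each residue class of times modulo $\tau$. The time average of the expected number of such gaps is then $\ls d\sqrt t/t=K^{-20}$.

Next put $d_1:=K^{-61}\sqrt t$. Apply Lemma \ref{lem:interval}(c), on successive time intervals of length $d_1^2$, at the points of a grid of mesh $d_1$. On time average, each of the $\ls K^{61}$ relevant grid points is within distance $\ls d_1$ of a gap of length at least $2y$, except with total probability $\ls K^{61}y/d_1=K^{-20}$.

Outside these two exceptional events, the sign changes form $\ls K^{20}$ groups of width $\ls d_1$ at mutual distances at least $d$. During the next $d^2/K^2$ steps each group evolves as if it were alone, by \eqref{eq:H2}. By Lemma \ref{lem:interval}(a), the even groups disappear and the odd ones coalesce with orbits of sharp walls. The total probability of failure is $\ls K^{20}d_1K/d=K^{-20}$. These orbits are thin by \eqref{eq:H1}. The delay $d^2/K^2$ is a fraction $K^{-42}$ of $t$.
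\end{proof}

\subsection{The induction}
The key estimate is that a wall which has split returns to a single wall with a tail of order $1/t$.

\begin{lemma}\label{lem:return}
Let $1\le k\le K$. Starting from any wall with $X^+-X^-\ls\sqrt T$, the probability that it is thin at none of the times $T,2T,\dots,kT$ is $\ls1/k$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:interval}(a) and \eqref{eq:H1},
\begin{equation}\label{eq:thin}
\text{a thin wall is thin after a time $s\in[T/2,2T]$, except with probability $\ls\e$.}
\end{equation}
We may assume $k\ge6$. Use Section \ref{sec:many} with $t=kT/2$. By Lemma \ref{lem:clean}, there is a time at most $T$ at which the wall is clean except with probability $\ls K^{-19}$. Restart at this time. The width is still $\ls\sqrt T$.

For a set $E$ that contains a left half-line and is bounded above, put $F:=\1_E-\1_{(-\infty,0)}$ and
\[
P:=\sum_xF(x),\qquad A:=\sum_x(x+\tfrac12)F(x),\qquad\mathcal I:=A-\tfrac12P^2.
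\]
Then $\mathcal I$ is the number of pairs $x<x'$ with $x\notin E$ and $x'\in E$. In particular $\mathcal I\ge0$. We apply this to $E=E^+_y(\zeta_s)$, with the origin placed at the initial wall.

Consider one period in \eqref{eq:gain}. An end at position $z$ adds $\Delta_e$ to $P$. It adds $z\Delta_e+\Delta_e^2/2$ to $A$ if it is a right end, and $z\Delta_e-\Delta_e^2/2$ if it is a left end. There is exactly one more right end than left ends.

Let $a$ be the number of sign changes in the sequence of long gaps. Each of them provides an end of a long plus gap that is at distance more than $y$ from all other such ends. Hence $\E(\sum_e\Delta_e)^2\ge a\sigma^2$. The positions $z$, the number $P$ and $\sum_e|\Delta_e|$ are all $\ls\sqrt t$. So the conditional mean of the increment of $\mathcal I$ is at most
\[
-\tfrac12\sigma^2(a-1)+\Lambda\sqrt t\,\Big(\sum_ew+\E|G^+|\Big).
\]

Sum this along any residue class of times modulo $\tau$. At the first time of the class, $\mathcal I\ls T$ and $U_y\ls K^{20}y$. By \eqref{eq:track}, the error terms add up to $\ls K^{-70}t\le T$. Since $\sigma^2\gs\tau$, we conclude that
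\[
t^{-1}\sum_{s<t}\Pb\big(a(\zeta_s)>1\big)\ls T/t\ls1/k.
\]
Combine this with Lemma \ref{lem:clean}. At some time $s<t$, the wall is clean and has $a=1$, except with probability $\ls1/k$. Such a wall is thin. By \eqref{eq:thin} it is again thin at one of the required multiples of $T$.
\end{proof}

Now let $T<t\le KT$, and write $t=t_0+nT$ with $0\le t_0<T$. Suppose that the orbit of the sharp wall is not thin at time $t$. Consider its last run of non-thin states among the times $t_0+jT$. By \eqref{eq:H1} and \eqref{eq:thin}, a run starts at a given $j$ with probability $\ls\e$, and the width is then $\ls\sqrt T$. Lemma \ref{lem:return} gives
\[
\Pb(\zeta_t\text{ is not thin})\ls\sum_{j\le n}\frac{\e}{n-j+1}\ls\e.
\]
This proves $\mathcal H(KT)$. Hence $\mathcal H(e^{CN})$ holds for every $C$, and all the estimates of this section are valid at all exponential times, for every small $\delta$.

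\subsection{Conclusion}

\begin{proof}[Proof of Lemma \ref{lem:coarse}]
Parts (i) and (iii) are Lemma \ref{lem:interval}(b).

To prove (iv) at a time $t'$, use Section \ref{sec:many} with $t=K^4t'$. Replace $\zeta$ by $-1$ outside $[0,\sqrt t]$. By (i), up to time $t'$ this matters only for $\ls K^{-2}\sqrt t$ sites near the two ends. By Lemma \ref{lem:clean}, at some time before $t/K^{10}$ the orbit is clean except with probability $\ls K^{-10}$.

Apply \eqref{eq:track} from that time. For $t'/K\le s\le t'$, the expected number of plus sites is constant up to an error $\ls K^{-10}\sqrt t$. With $z=K^{-19}\sqrt{t'}$ we also get $\E U_z(\zeta_s)\ls K^{-1}\sqrt t$. Dividing by $\sqrt t$ gives (iv).

For (ii), we first prove the following claim. \emph{Let $t\ge K^{1000}$. If $\zeta\le\zeta'$ differ only in an interval of length $\ls\sqrt t/K$, then they coalesce by time $2t$ except with probability $\ls1/K$.}

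By (i), we may assume that both equal $-1$ outside an interval of length $\ls\sqrt t$. By Lemma \ref{lem:clean}, at some time before $t/K^2$ both are clean except with probability $\ls K^{-18}$. At that time they still differ only in an interval of length $\ls\sqrt t/K$. Restart there.

Along a residue class of times modulo $\tau$, let $D_j:=|E^+_y(\zeta')|-|E^+_y(\zeta)|$ at the $j$th time of the class. Then $0\le D_j\ls\sqrt t$ and $D_0\ls\sqrt t/K$. By \eqref{eq:gain} and \eqref{eq:track},
\[
D_{j+1}-D_j=S_j+e_j,\qquad\E\sum_j|e_j|\ls K^{-70}\sqrt t,
\]
where $S_j$ is the signed sum of the centred displacements, and $|S_j|\ls\sqrt t$. At the last time $n$ of the class, $\E D_n\ls\sqrt t/K$, and so $\E D_n^2\ls t/K$. Expanding the squares gives $\E\sum_jS_j^2\ls t/K$.

Call an end of a long plus gap of either configuration \emph{lonely} if no other such end, of either configuration, lies within distance $y$. A lonely end contributes $\sigma^2$ to the conditional variance of $S_j$. So on time average a lonely end exists with probability $\ls1/K$.

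By Lemma \ref{lem:clean}, there is therefore a time before $t$ at which both configurations are clean and no end is lonely, except with probability $\ls1/K$. Their groups of sign changes are then matched in pairs at distance $\ls y$. The pairs are at least $d/3$ apart, and the configurations agree between them. By Lemma \ref{lem:interval}(a), all pairs coalesce in the next $d^2/K^2$ steps, except with probability $\ls K^{20}yK/d$. This proves the claim.

Apply the claim successively with $t=K^{1000+2j}$ for $j=0,1,\dots$, using (i) to confine the disagreement between applications. A disagreement at one site survives to time $t$ with probability $\ls K^{500}t^{-1/2}$. Since $\delta$ can be taken arbitrarily small, this is (ii).
\end{proof}

\section{Short scales: Proofs of Lemmas \ref{lem:nuc} and \ref{lem:input}}\label{sec:base}

We return to the original solutions. In statements about profiles, lengths are measured in units of $N$ sites. Let $S_t$ be the solution operator of \eqref{eq:pde}. Identify $\eta$ with the function $x\mapsto\eta(\lfloor Nx\rfloor)$, and call $\bar\eta:=S_1\eta$ its \emph{profile}. We use freely the comparison principle, parabolic regularity, and the fact that changing the data at distance $d$ changes the solution at time $t$ by at most $Ce^{Ct-d}$.

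Fix $\delta_0<\rho_*/8$ such that $R'<0$ on $[\rho_*-5\delta_0,\rho_*+5\delta_0]$. We say that $\eta$ is \emph{plus} on $J$ if $\bar\eta\ge\rho_*-\delta_0$ on $J$. We define \emph{minus} symmetrically. Every statement below has a symmetric counterpart.

\subsection{Wells and fronts}
Let $h^+,h^-,h^0$ be functions of $(t,x)$ with values in $[0,1]$. In the \emph{driven} version of a pair of solutions $\eta\le\eta'$, both spins at $x$ are in addition set to $\pm1$ at rate $h^\pm$, and $\eta(x)$ is set to $\eta'(x)$ at rate $h^0$. The rates are averaged over lattice cells. The associated equation is
\[
\partial_tu=\tfrac12\partial_x^2u+R(u)+h^+(1-u)-h^-(1+u)+h^0(u'-u),
\]
where the upper profile $u'$ solves the same equation without the last term. Its solution operator is $S^h_{s,t}$.

Driving amounts to raising the rates of resets, which are $c_0$. So the relative entropy of the driven law is at most
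\begin{equation}\label{eq:entropy}
\mathcal E:=CN\iint\big((h^+)^2+(h^-)^2\big)+C\,\E\int\sum_x(h^0)^2\1_{\{\eta_t(x)\ne\eta_t'(x)\}}\,dt,
\end{equation}
with the expectation taken under the driven law. An event of driven probability at least $1/2$ has original probability at least $e^{-2\mathcal E}/4$.

The next two lemmas are proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:hydro}
Fix $T$, and let $u$ solve the driven equation with the initial data of the process. Uniformly in these data, in the fields and in $1\le t\le T$, we have $|\E\eta_t(x)-u(t,x/N)|\le CN^{-1/3}$. For $N^{-1/4}\le\delta\le1$ and any interval $J$,
\[
\Pb\Big(\sup_J|S^h_{t-1,t}\eta_{t-1}-u(t,\cdot)|>\delta\Big)\le CN(1+|J|)e^{-c\delta^2N}.
\]
\end{lemma}

\begin{lemma}\label{lem:contract}
For every $\alpha>0$ and all large $T$ there is $L$ such that the following holds for large $N$. If $\eta\le\eta'$ differ only at $y$, and $\bar\eta\ge\rho_*-3\delta_0$ within distance $L$ of $y/N$, then the expected number of disagreements at time $T$ is at most $\alpha$.
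\end{lemma}

Let $\Uc$ be the decreasing stationary solution of \eqref{eq:pde} that joins $\rho_*$ to $-\rho_*$, with $\Uc(0)=0$. We use the stability theorem of Fife and McLeod \cite[Theorem 3.1]{FM} in the following form. If $u\ge\rho_*-\delta_0$ on $(-\infty,-L]$ and $u\le-\rho_*+\delta_0$ on $[L,\infty)$, then
\begin{equation}\label{eq:FM}
\|S_tu-\Uc(\cdot-a)\|_\infty\le C_Le^{-ct}\quad\text{for some }|a|\le C_L.
\end{equation}
The constants depend on $u$ only through $L$. Indeed, after a time depending only on $L$, the solution lies between two translates of $\Uc$ up to a prescribed small error. The squeezing argument of \cite[Section 3]{Chen} uses nothing else.

Fix a large $L_0$. We say that $\eta$ has a \emph{front at $a$} if it is plus to the left of $a-L_0$ and minus to the right of $a+L_0$. This and similar statements are understood in a window of exponential size that shrinks at bounded speed. By \eqref{eq:speed}, what happens outside the window is irrelevant.

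\begin{lemma}\label{lem:wells}
There is an integer $T_*$ with the following properties. In (i) and (ii), $t\ge T_*$ is an integer, and the exceptional probability is at most $e^{-cN}$ times the space-time volume considered.
\begin{enumerate}
\item[(i)] If $\eta$ is plus on $J$, then $\bar\eta_t\ge\rho_*-\delta_0/2$ on $J$ shortened by $Ct$ at both ends.
\item[(ii)] If $\eta$ has a front at $a$, then $\eta_t$ has a front within $Ct$ of $a$.
\item[(iii)] Let $M\in\{M_1,M_2\}$. If $\eta$ is plus within distance $CM$ of $x/N$, then $\eta_M(x)=\eta^+_M(x)$ except with probability $e^{-c\min(M,N)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $T_*\le t\le2T_*$, parts (i) and (ii) follow from Lemma \ref{lem:hydro}, the stability of $\rho_*$, and \eqref{eq:FM}. Larger times follow by iteration.

For (iii), take $T_*$ so large that Lemma \ref{lem:contract} holds with $\alpha=1/4$. Let $W_j$ be the sum of $e^{-\kappa|z-x|/N}$ over the sites $z$ at which $\eta_{jT_*}$ and $\eta^+_{jT_*}$ differ. Choose $\kappa$ small, using \eqref{eq:speed}. Changing one site at a time then gives
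\[
\E[W_{j+1}\mid\text{past}]\le\tfrac12W_j+CNe^{-\kappa M}
\]
whenever $\eta_{jT_*}$ is plus within distance $2M$ of $x/N$. Now use (i) and $W_0\le CN$.
\end{proof}

For $i=1,2$, let \emph{system $i$} be the construction of Section \ref{sec:censor} with $M=M_i$ and $r=r_i$, and put $\mu_i:=\min(M_i,N)$. By Lemma \ref{lem:wells}, a defect has probability at most $e^{-c\mu_i}$. So there is $c_1>0$ such that, for a given solution and in a region of diameter $e^{2c_1\mu_i}$, the following hold except with probability $e^{-c_1\mu_i}$.
\begin{itemize}
\item The maps $\Phi_k$ give the true evolution and there are no defects. The skeleton is therefore the $\Psi$-orbit.
\item If the solution is plus on an interval at one step, then at the next step its skeleton is $+1$ on this interval shortened by $3r_i$ sites at both ends.
\item If the skeleton is $+1$ on an interval, then the solution is plus on this interval shortened by $r_i$ sites at both ends.
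\end{itemize}
We use these facts to pass between the solutions and the two systems. In particular, in system $i$ the orbit of a sharp wall stays thin, and within $10r_i$ sites of the front, for $e^{c_1\mu_i}$ steps, except with probability $e^{-c_1\mu_i}$. This proves Lemma \ref{lem:input}(i).

We also need a way to remove $k$ given disagreements. Follow the $k$ sites under the exchange marks. Require that in one unit of time each of them meets a reset, and is never in the range of a flip mark that is not a reset. Then:
\begin{equation}\label{eq:kill}
\text{given the exchange marks, this event has probability at least $e^{-Ck}$.}
\end{equation}
The event erases the $k$ disagreements. Given the exchange marks, conditioning on it can only shrink the set that dominates the spread of any other disagreement.

\subsection{The front is not pinned}
The hydrodynamic estimates are too coarse to see the diffusion of a front. We obtain it by coupling a wall with its translate.

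\begin{lemma}\label{lem:unpin}
In system $i$ there is $t_1\le e^{o(\mu_i)}$ such that the orbit of the sharp wall at $0$ satisfies $\Pb(X^-_{t_1}>10r_i)\ge e^{-o(\mu_i)}$.
\end{lemma}

\begin{proof}
Work first in system $1$. At each step up to $e^{c_1\mu_1}$, with probability at least $1/2$, the orbit is a thin wall $\zeta$ that has a front with tolerance $2\delta_0$ in place of $\delta_0$. Indeed, the skeleton equals the solution near the front, dominates it on the left, and is dominated by it on the right.

Let $\zeta'$ be the translate of such a $\zeta$ by one site. We claim that $\Psi_1\zeta$ and $\Psi_1\zeta'$ can be coupled so as to be equal with probability $p\ge e^{-o(\mu_1)}$.

One obtains $\zeta'$ from $\zeta$ by flipping one spin and then exchanging across at most $10r_1+1$ bonds, each used once. On the time interval $[0,1]$, glue together the couplings of marks given by Lemma \ref{lem:dipole} for these bonds. After time $1$, use identical marks. Compare the two copies of the marks on the three pairs of initial data $(\zeta,\zeta')$, $(\1,\1)$ and $(-\1,-\1)$.

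At time $1$, the expected number of disagreements is at most $CM_1$ in total, and at most $C$ per unit of macroscopic length. With probability $1-o(1)$ there are at most $M_1^2$ of them. The configurations interpolating between the two members of a pair then have the same profile up to $o(1)$.

Fix $\alpha>0$. Lemma \ref{lem:contract} applies to every disagreement farther than a constant from the front. At a fixed later time the expected number of disagreements is therefore at most $C\alpha M_1+C_\alpha$. By Markov's inequality and \eqref{eq:kill}, all three pairs coalesce with probability at least $e^{-C\alpha M_1}$.

On this event the outputs of $\Psi_1$ agree, unless there is a tie or a truncation error near the wall. Those have probability at most $e^{-c\mu_1}$. As $\alpha$ is arbitrary, the claim follows.

The martingale \eqref{eq:mart} is a function of the current wall that increases by $1$ under translation by one site. By the claim, its next value $Z$ can be coupled with a copy of $Z+1$ so that the two agree with probability $p$. This forces $\Var Z\ge p/4$. Thus $\Var X_t\ge p(t-1)/8$.

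Take $t=N^{50}/p$. The variable $X_t$ is symmetric and bounded by $3r_1t$, so $\Pb(X_t\ge N^{20})\ge e^{-o(\mu_1)}$. This proves the lemma for $i=1$. It also shows that the true front advances by $N^{18}$ with probability at least $e^{-o(\mu_1)}$, which gives the lemma for $i=2$.
\end{proof}

The case $i=2$ is Lemma \ref{lem:input}(ii).

\begin{lemma}\label{lem:gambler}
In system $i$, let $1000r_i\le Y\le e^{o(\mu_i)}$. Each of the following occurs within $e^{o(\mu_i)}$ steps with probability at least $e^{-o(\mu_i)}$.
\begin{enumerate}
\item[(a)] A constant interval of length $1000r_i$ produces one of length $Y$ and of the same sign.
\item[(b)] Two sharp walls of either orientation, started at distance at most $Y$, become thin walls within distance $1000r_i$ of each other.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), consider the two sharp walls at the ends of the interval. While two thin walls are at least $50r_i$ apart, they use disjoint marks and evolve as independent copies. For independent copies, let $Z$ be the difference of the two martingales \eqref{eq:mart}, taken with a large horizon $e^{o(\mu_i)}$.

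Except with probability $e^{-c_1\mu_i}$, the martingale $Z$ stays within $20r_i$ of the distance between the walls and has increments at most $40r_i$. By Lemma \ref{lem:unpin}, independence and symmetry, from any thin state it changes by at least $1$ in $t_1$ steps with probability at least $e^{-o(\mu_i)}$.

Stop $Z$ when it leaves $[100r_i,2Y]$. The expected time until this happens, or until a wall ceases to be thin, is at most $Y^2e^{o(\mu_i)}$. Optional stopping gives probability at least $c/Y$ for (a) and at least $1/4$ for (b).
\end{proof}

\subsection{Moving profiles at small cost}

\begin{lemma}\label{lem:push}
There is $h_0>0$ such that the following holds for $\log^{-20}N\le h\le h_0$ and $\ell:=h^{-1/4}$. Let $J$ be an interval of length at most $10\ell$. Consider one or two solutions, each with $\bar\eta_0\ge-h^2$ on a subinterval of $J$ of length $\ell$. With probability at least $e^{-C\sqrt hN}$, all of them are plus on $J$ at a prescribed integer time of order $\ell/h$.

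The same bound holds for this event together with a symmetric one on an interval at distance at least $3\ell$ from $J$.
\end{lemma}

\begin{proof}
Drive with $h^+=h$ on the $\ell$-neighbourhood of $J$, from time $1$ to time $C\ell/h$. Then $\mathcal E\le Ch^2\ell^2N/h=C\sqrt hN$. Put $v_j:=S^h_{j,j+1}\eta_j$, so that $v_0=\bar\eta_0$. By Lemma \ref{lem:hydro}, with driven probability $1-o(1)$,
\[
|v_{j+1}-S^h_{j+1,j+2}v_j|\le N^{-1/4}
\]
on this neighbourhood for all relevant $j$.

First compare with $\dot z=R(z)+h(1-z)$. At each unit of time we lose $h^2$ in height and $C\log(1/h)$ in length. After $C\log(1/h)$ units of time, $v\ge\rho_*$ on an interval of length $\ell/2$.

Next let $\phi$ solve $\frac12\phi''+R(\phi)+\frac h2(1-\phi)=0$, with $\phi(0)=\rho_*$ and $\phi'(0)=0$. Continue it by $-1$ once it reaches $-1$. Until then,
\[
\tfrac14\phi'^2=V(\phi)-V(\rho_*)+\frac h2\int_\phi^{\rho_*}(1-s)\,ds.
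\]
The wells are nondegenerate and of equal depth. So $\phi$ reaches $-1$ within distance $C\log(1/h)$, and some translate of $\phi$ lies below $v$.

For $c$ small and $|\dot a|\le ch$, the function $\phi(x-a(t))+ch(t-j)$ is a subsolution of the driven equation for $j\le t\le j+1$. This holds as long as $\{\phi(\cdot-a)>-1\}$ stays in the driven region. Where $\phi>-1$ we use the spare half of the field, and elsewhere we use $R(-1)>0$.

The margin $ch$ absorbs the error $N^{-1/4}$. So $\phi$ can be slid at speed $ch$ to any point of the $\ell/2$-neighbourhood of $J$, and kept there. At the final time $v\ge\rho_*$ on this neighbourhood, and the solution is plus on $J$. For the last assertion, use both fields at once; their supports are disjoint.
\end{proof}

Iterate the lemma, doubling $\ell$ each time. The costs $\sqrt h$ decrease geometrically, so we obtain:
\begin{equation}\label{eq:grow}
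\begin{gathered}
\text{if $\bar\eta\ge-h^2$ on an interval of length $h^{-1/4}$, then with probability at least $e^{-C\sqrt hN}$}\\
\text{the solution becomes plus on a concentric interval of length $\log^3N$.}
\end{gathered}
\end{equation}
The time needed is a power of $\log N$.

\begin{lemma}\label{lem:MW}
For every small $h$ there is $T_h$ such that the following holds for large $N$. If $S_{T_h}\eta(0)\le h^3$, then with probability at least $e^{-\sqrt hN}$ we have $\bar\eta_{T_h}\le h^2$ on the centred interval of length $h^{-1/4}$.
\end{lemma}

\begin{proof}
Put $A=h^{-1/4}$ and $u(t)=S_t\eta$. For $t\ge1$, the derivatives $u_x,u_{xx}$ are bounded and $u\ge-1+c$. Let $f$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For large $D$, put $T_h:=D^2+1$ and
\[
\varphi(t,x):=f\big(\log|(t-T_h,x)|/\log D\big).
\]
As $D\to\infty$, the function $q:=|\nabla\varphi|+|\varphi_{xx}|$ tends to $0$ both uniformly and in $L^2(\R^2)$.

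For $|a|\le A$, the function $u(t,x+a\varphi(t,x))$ equals $u$ at $t=1$ and solves \eqref{eq:pde} up to an error at most $CAq$. It is thus a supersolution of the equation driven by $h^-=C'Aq$ on $[1,T_h]$. Take $a=-x$. The driven solution at time $T_h$ is then at most $u(T_h,0)\le h^3$ on $[-A,A]$.

Choose $D$ so large that $\mathcal E\le\sqrt hN/4$, and apply Lemma \ref{lem:hydro}.
\end{proof}

\subsection{Nucleation}

\begin{proof}[Proof of Lemma \ref{lem:nuc}]
Let $h=h_N\to0$ so slowly that the fixed-$h$ statements above and below hold, and that $T_h\le\sqrt{\log N}$. Let $\eta^\circ$ equal $\eta$ on the sites of $[-N^2,N^2]$ and $+1$ elsewhere. Define
\[
\Nc:=\{\eta:S_{T_h}\eta^\circ(0)\le h^3\}.
\]
This event is decreasing. Since $0\le S_{T_h}\eta^\circ(0)-S_{T_h}\eta(0)=o(h^3)$, one of $\pm\eta$ always belongs to $\Nc$.

(ii) Start from $\eta\in\Nc$. By Lemma \ref{lem:MW} and \eqref{eq:grow}, with probability $\gs1$ the solution becomes minus on an interval of length $\log^3N$. Its skeleton in system $1$ then contains a minus interval of $1000r_1$ sites. By Lemma \ref{lem:gambler}(a) this grows to $N^{10}$ sites. The skeleton in system $2$ then contains a minus interval of $1000r_2$ sites. A second use of Lemma \ref{lem:gambler}(a) makes it grow to length $Y$.

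Each stage starts afresh by the Markov property. A stage in system $i$ succeeds with probability at least $e^{-o(\mu_i)}$, which dominates the error $e^{-c_1\mu_i}$ of passing between descriptions.

(i) If $\eta$ is plus on a large window, then $\eta\notin\Nc$. So $\Gamma\le e^{-cN}$ by Lemma \ref{lem:wells}(i).

For the lower bound, argue as in \eqref{eq:kill}. With probability at least $e^{-CN}$, resets make all spins equal to $-1$ at time $1$ on an interval of any fixed macroscopic length. By \eqref{eq:grow} with $h_0$, at a further cost $e^{-CN}$, the solution enters $\Nc$ at a deterministic time before $2M_2$. The probability $\Pb(\eta^+_t\in\Nc)$ increases with $t$. Thus $\Gamma\ge e^{-CN}$, and $\Pb(\eta^+_t\in\Nc)\le2\Gamma$ for all $t\le2M_2$.

We turn to the defects. If $\Phi_1\1=\Phi_1(-\1)$ on $[-r,r]$, then $\Phi_1\1\in\Nc$ or $-\Phi_1(-\1)\in\Nc$. This has probability at most $2\Gamma$.

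It remains to compare $\eta^+$ with the solution $\eta'$ started from $\1$ at time $M_2$. Consider the times $M_2+jN$, up to $2M_2-N$. Except with probability $\ls\Gamma$, at none of them does $\eta^+$ have a translate by at most $3r$ sites in $\Nc$.

Suppose that there is no such translate at one of these times. Then $S_{T_h}\eta^+\ge h^3/2$ on the corresponding window. By Lemma \ref{lem:hydro}, after a time depending only on $h$, both solutions are plus on a slightly smaller window with conditional probability $1-o(1)$. By Lemma \ref{lem:wells}(iii) with $M_1$, they then come to agree on $[-r,r]$ before the next of these times, with conditional probability at least $1/2$.

There are of order $N^2$ such trials, so it is negligible that all of them fail. After one success the two solutions agree at $(0,2M_2)$, by \eqref{eq:speed}. Hence $\Pb(\Phi_2\Phi_1\1(0)\ne\Phi_2\1(0))\ls\Gamma$. A union bound and symmetry complete the proof of (i).

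(iii) This follows from Lemmas \ref{lem:hydro} and \ref{lem:wells}(i).
\end{proof}

\subsection{Coalescence}

\begin{proof}[Proof of Lemma \ref{lem:input}(iii)]
By monotonicity and symmetry there are two cases: two sharp walls with the same orientation, and a minus interval in a plus background. In the second case the solution dominates the two solutions started from the sharp walls at the ends of the interval.

By Lemma \ref{lem:gambler}(b) in system $2$ and monotonicity, we may assume that the two sharp walls are at most $N^5$ sites apart. It then suffices to show that the true solutions coalesce with probability $e^{-o(N)}$ in time $e^{o(\mu_1)}$. Both walls keep their fronts throughout, except with probability $e^{-cN}$. By Lemma \ref{lem:gambler}(b) in system $1$, we may assume that the fronts are within $CM_1$ of the origin.

\emph{A minus interval.} Apply Lemma \ref{lem:push} to both walls, with $\ell=\log^3N$ and $J=[-3\ell,3\ell]$. At cost $e^{-o(N)}$, the left wall becomes plus to the left of $2\ell$, and the right wall becomes plus to the right of $-2\ell$. By Lemma \ref{lem:wells}(iii), after a further time $M_1$ the solution agrees with $\eta^+$ throughout the region that the interval can have influenced.

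\emph{Two ordered walls $\eta\le\eta'$.} Fix small $h,\delta>0$. Suppose that both fronts lie in $[-5\ell,5\ell]$. Use Lemma \ref{lem:push} to make $\eta$ plus on $[-7\ell,-2\ell]$ and $\eta'$ minus on $[2\ell,7\ell]$. Then both fronts lie in $[-5\ell/2,5\ell/2]$. Iterate from $\ell=\log^3N$. At total cost $e^{-C\sqrt hN}$, the fronts come within a distance $L=L(h)$ of the origin.

Next let the pair evolve freely for time $\sqrt{\log N}$, and iterate Lemma \ref{lem:hydro} with error $N^{-1/4}$. By \eqref{eq:FM}, with probability $1-o(1)$ the two profiles are within $e^{-c\sqrt{\log N}}$ of $\Uc(\cdot-a)$ and $\Uc(\cdot-b)$ on $|x|\le2\log^3N$. Here $|a|,|b|\le L+C$ and $a\le b+o(1)$.

After one more unit of time, drive the pair with a small constant $h^0=\alpha$ on $|x|\le\log^3N$. Since $|\Uc''|\le C|\Uc'|$, we have
\[
\Uc(x-b)-\Uc(x-a)\ge c\delta\,|\Uc'(x-a)|\qquad\text{whenever }b-a\ge\delta.
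\]
So $\Uc(x-a-c\alpha\delta t)$ is a subsolution for the lower profile until it comes within $\delta$ of the upper one. This takes time at most $CL/(\alpha\delta)$.

By Lemma \ref{lem:hydro}, the expected number of disagreements in the driven region is at most $CLN$ throughout. At the end, the expected number in $|x|\le\frac12\log^3N$ is at most $C\delta N$. By \eqref{eq:entropy}, $\mathcal E\le C\alpha L^2N/\delta$. By \eqref{eq:kill} and \eqref{eq:speed}, at a further cost $e^{-C\delta N}$ the two solutions agree on $|x|\le\frac14\log^3N$.

Let them evolve for another time $M_1$. With probability $1-o(1)$ they still agree on $|x|\le\frac18\log^3N$. Elsewhere in the region that the initial disagreement can have reached, they agree by Lemma \ref{lem:wells}(iii). So they coalesce with probability at least
\[
\exp\big(-C(\sqrt h+\delta+\alpha L^2/\delta+o(1))N\big).
\]
Choose $h$ and $\delta$ small, and then $\alpha$ small. This probability is $e^{-o(N)}$, as required.
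\end{proof}

\appendix
\section{Hydrodynamic estimates}\label{sec:app}

Let $p_s$ be the transition function of one stirring particle, which is a simple random walk of rate $N^2$. Times are bounded by a fixed $T$.

\begin{lemma}\label{lem:TV}
Start a fixed number of labelled stirring particles within a bounded distance of $x$. At time $s$, their law is within total-variation distance $C\log(2+N^2s)/(1+N\sqrt s)$ of the law of independent walks started at $x$.
\end{lemma}

\begin{proof}
The two generators differ only when two particles are adjacent, and then by $N^2/2$ times a mixed second difference in their positions. Apply this difference to the independent semigroup at time $s-v$, acting on a function bounded by $1$. The result is at most $C/(1+N^2(s-v))$.

Two stirring particles are adjacent at time $v$ with probability at most $C/(1+N\sqrt v)$, because their distance is a reflected random walk. Integrating over $v$ in Duhamel's formula gives the bound for equal starting points. Moving the starting points of the independent walks to $x$ costs $C/(1+N\sqrt s)$.
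\end{proof}

\begin{lemma}\label{lem:dipole}
For each bond there is a coupling of two copies of the marks with the following property. For any two initial configurations related by the exchange across that bond, the disagreement at time $s$ is contained in a random set of expected size at most $C/(1+N\sqrt s)$. The law of this set is translation covariant and does not depend on the configurations.
\end{lemma}

\begin{proof}
Follow the two exchanged particles. Use the same marks in both copies, except that the bond between the two particles has independent clocks whenever they are adjacent. When one of these clocks rings, the copies coincide. This has not happened by time $v$ with probability at most $C/(1+N\sqrt v)$.

If a mark other than an exchange has one of the two particles in its range before then, use identical marks from that moment on. This event has probability at most $C/N$. Afterwards the disagreement is dominated by a branching random walk of bounded mean size.
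\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:hydro}]
A change of the spin at $y$ affects the spin at $x$ after time $v$ with probability at most $C(p_v*\nu_v)(x-y)$, for some probability measure $\nu_v$. This is the first moment of the dominating branching walk. So the influences of flips on $\E\eta_v(x)$ have sum at most $C$ and maximum at most $C/(N\sqrt v)$.

For exchanges, use Lemma \ref{lem:dipole} for time $v/2$ and identical marks afterwards. Their influences have sum at most $C/(N\sqrt v)$ and maximum at most $C/(N^2v)$.

Let $\mathcal G_t$ be the filtration in real time, and let $0<s\le\min(t,1)$. The Doob martingale of $\E[\eta_t(x)\mid\mathcal G_{t-s}]$ has jumps at most $C/(N\sqrt s)$. Its predictable variation is at most
\[
C\int_s^T\Big(\frac1{N\sqrt v}+\frac{N^2}{(N\sqrt v)^3}\Big)dv\le\frac C{N\sqrt s}.
\]
Bernstein's inequality for martingales gives, for $\delta\le2$,
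\begin{equation}\label{eq:conc}
\Pb\big(|\E[\eta_t(x)\mid\mathcal G_{t-s}]-\E\eta_t(x)|>\delta\big)\le2e^{-c\delta^2N\sqrt s}.
\end{equation}

Put $f_x(\eta):=-2\eta(x)c(x,\eta)$ and $s=N^{-2/5}$. Trace the sites on which $f_x$ depends backwards for time $s$. They meet a mark other than an exchange with probability $O(s)$. By Lemma \ref{lem:TV},
\begin{align*}
\E[f_x(\eta_t)\mid\mathcal G_{t-s}]&=R\big(p_s*\eta_{t-s}(x)\big)+O(s),\\
\E[\eta_t(x)\mid\mathcal G_{t-s}]&=p_s*\eta_{t-s}(x)+O(s).
\end{align*}
Together with \eqref{eq:conc}, this yields $\E f_x(\eta_t)=R(\E\eta_t(x))+O(N^{-2/5})$ for $t\ge s$.

The field terms are linear in the spins. So $\E\eta_t(x)$ solves the spatially discretized equation up to this error. The kernel $p_v$ is within $C/(N\sqrt v)$ of the heat kernel in $L^1$. Duhamel's formula and Gronwall's lemma give the first assertion.

For the second assertion, apply the first one to both terms in \eqref{eq:conc} with $s=1$. Then take a union bound over the lattice points of $J$, and use the Lipschitz continuity of the profiles.
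\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:contract}]
Let $D(t):=\sum_x\E(\eta'_t-\eta_t)(x)$, which is twice the expected number of disagreements. Then $D(t)\le2e^{Ct}$ and
\[
D'(t)=\sum_x\E\big[f_x(\eta'_t)-f_x(\eta_t)\big].
\]
Take $s=N^{-2/5}$ and condition on $\mathcal G_{t-s}$. Pass from $\eta_{t-s}$ to $\eta'_{t-s}$ by raising one spin at a time.

Consider raising the spin at $z$ in an intermediate configuration $\zeta$, and trace the sites of $f_x$ backwards. Histories that contain a flip mark contribute $O(s)$ in total over $x$. In the other histories, one of the backward particles ends at $z$. Sum over $x$ by translation invariance and apply Lemma \ref{lem:TV}. The contribution of this spin to $D'(t)$ is
\begin{equation}\label{eq:lin}
2\sum_{x}p_s(x)\,R'\big(p_s*\zeta(z-x)\big)+o(1).
\end{equation}

There is a constant $t_0$ with the following property. For any $T$ and all large $L$, the solutions of \eqref{eq:pde} started from $\eta$ and $\eta'$ lie within $4\delta_0$ of $\rho_*$, for $t_0\le t\le T$ and within distance $L/2$ of $y/N$. By Lemma \ref{lem:hydro} and \eqref{eq:conc}, with probability $1-o(1)$ both $p_s*\eta_{t-s}$ and $p_s*\eta'_{t-s}$ lie within $5\delta_0$ of $\rho_*$ there. So does $p_s*\zeta$ for every intermediate $\zeta$.

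On this event, \eqref{eq:lin} is at most $-c$ for every $z$ within $LN/4$ sites of $y$. It is always bounded. The number of disagreements has bounded second moment, and the expected number beyond $LN/4$ sites tends to $0$ as $L\to\infty$.

Since $D(t-s)=D(t)+O(s)$, we obtain $D'(t)\le-cD(t)+o(1)$ on $[t_0,T]$. Here $c$ does not depend on $T$, and the error vanishes as $N\to\infty$ and then $L\to\infty$. Hence $D(T)\le2e^{Ct_0-c(T-t_0)}+o(1)$, which proves the lemma.
\end{proof}

\end{document}
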